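# The exact asymptotics of Pickands' constant as α → 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pickands' constant $\mathcal H_\alpha$ is the unknown factor in the tail asymptotics of Gaussian maxima and Gaussian storage processes. For small $\alpha$ the best known bounds differ by a factor exponential in $1/\alpha$. We determine $\mathcal H_\alpha$ up to a factor $1+o(1)$ as $\alpha\to0$. The answer involves the first zero of the Airy function, and it rules out every formula given by a finite product of gamma functions. We also obtain sharp expansions, as the Hurst index tends to zero, for the expected maximum of fractional Brownian motion and for the mean content of fractional Brownian storage.

## 1. Introduction

Let $B_H$ be fractional Brownian motion with $\operatorname{Var}B_H(t)=|t|^{2H}$, and put $\alpha=2H$. Pickands' constants are

$$
\mathcal H_\alpha[0,\rho]=E\max_{0\le t\le\rho}e^{\sqrt2B_H(t)-t^{2H}},\qquad 
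\mathcal H_\alpha=\lim_{\rho\to\infty}\frac{\mathcal H_\alpha[0,\rho]}{\rho}.
$$

Since Pickands [P], tail asymptotics of Gaussian suprema have been expressed through these numbers. For example, they are the only non-explicit factors in the overflow asymptotics of Dębicki and Liu [DL, Theorems 3.1 and 3.3] for Gaussian storage. Their evaluation is a long-standing problem [DM]. The only known values are $\mathcal H_1=1$ and $\mathcal H_2=1/\sqrt\pi$.

### Previous results

It was long conjectured that $\mathcal H_\alpha=1/\Gamma(1/\alpha)$. Dieker and Yakir [DY] gave numerical evidence against this, and Harper [Ha] disproved it for small $\alpha$. Shao [S] had shown that $\mathcal H_\alpha^{\alpha}$ is of order $\alpha$. The best bounds I know give

$$
3.13\le\liminf_{\alpha\to0}\frac{\mathcal H_\alpha^{\alpha}}{\alpha}\le\limsup_{\alpha\to0}\frac{\mathcal H_\alpha^{\alpha}}{\alpha}\le21.23 .
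$$

The lower bound is Harper's. The upper bound is due to Borovkov, Mishura, Novikov and Zhitlukhin [BMNZ].

The latter authors also placed $\sqrt H\,E\max_{[0,1]}B_H$ asymptotically between $0.2055$ and $1.695$ as $H\to0$. Bisewski, Dębicki and Mandjes [BDM] obtained the same range for the mean storage content, and Bisewski [B] improved the lower bounds. To my knowledge, the leading constant was not known in any of these problems.

### New results

Let $\gamma$ be Euler's constant, and let $-a=-2.3381\ldots$ be the largest zero of the Airy function $\mathrm{Ai}$.

**Theorem 1.** *As $H=\alpha/2\to0$,*

$$
\boxed{\;\mathcal H_{2H}\sim\frac{e^{1/2-2\gamma}}{2\pi\,\mathrm{Ai}'(-a)}\;H^{-2/3}\,(e^3H)^{1/(2H)}\,\exp\!\big(-aH^{-1/3}\big).\;}
$$

*In particular, $\mathcal H_\alpha^\alpha/\alpha\to e^3/2=10.04\ldots$*

The last factor shows that the old conjecture cannot be repaired with further gamma factors.

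**Corollary.** *There is no identity $\mathcal H_\alpha=\prod_{j=1}^J\Gamma(r_j(\alpha))^{s_j(\alpha)}$ valid for small $\alpha>0$, with $r_j>0$ and $s_j$ real functions meromorphic at $0$.*

Such products include all factors $r(\alpha)^{s(\alpha)}$, because $r=\Gamma(r+1)/\Gamma(r)$.

Theorem 1 comes from a description of the whole law of a maximum. For $H\le1/2$, let $X_H$ be the centred stationary Gaussian process with covariance

$$
K_H(t)=H^{-1}(1-|t|^{2H})_+ ,
$$

and put $M_H=\max_{[0,1]}X_H$. On $[0,1]$, the process $X_H-X_H(0)$ has the law of $\sqrt{2/H}\,B_H$.

Let $D_\nu$ be the parabolic cylinder function, and let $x_H$ be the largest zero of

$$
D(x)=D_{1/H-1}(\sqrt H\,x).
$$

Let $G$ be Barnes' function, and put $A_*=e^{1-2\gamma}/(2\pi)$.

**Theorem 2.** *(i) As $H\to0$, $M_H-x_H$ converges in law, with all moments, to the variable $Y$ given by*

$$
Ee^{pY}=A_*^p\,\Gamma(1-p)\,\frac{G(4-2p)}{G(1-p)G(2-p)^2G(4-p)},\qquad p<1 .
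$$

*(ii) There is an absolute constant $C$ such that, for all small $H$ and all $x\ge x_H+1$,*

$$
1\le\frac{P(M_H>x)}{\mathcal H_{2H}\,(2\pi)^{-1/2}e^{-Hx^2/4}D(x)}\le1+\frac{C}{(x-x_H)^2}.
$$

Up to translation, $Y$ has the law found by Fyodorov, Le Doussal and Rosso [FLR] for logarithmically correlated fields. Part (ii) is a form of Pickands' theorem that is uniform in $H$.

**Theorem 3.** *Fix $c,\rho>0$, and let $Q_H=\sup_{t\ge0}(B_H(t)-ct)$ be the stationary storage content. As $H\to0$,*

$$
\begin{aligned}
E\max_{[0,1]}B_H&=\sqrt{\frac H2}\Big(\frac2H-\frac a{H^{1/3}}-3+o(1)\Big),\\
EQ_H&=\sqrt{\frac H2}\Big(\frac2H-\frac a{H^{1/3}}+\log\frac H{2c^2}-\frac12-2\gamma+o(1)\Big),\\
\mathcal H_{2H}[0,\rho]&\sim\exp\big(2H^{-1/2}-1/2\big).
\end{aligned}
$$

These results do not evaluate $\mathcal H_\alpha$ at a fixed $\alpha$, and no rate of convergence is claimed in Theorem 1.

### Method

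Self-similarity gives an exact differential equation of Fisher–KPP type for $P(M_H>x)$ (Section 3). A Wronskian identity then links the far tail, where $\mathcal H_\alpha$ appears, to the bulk of the law (Section 4). In the bulk, every subsequential limit has a tail $(Ay+B+o(1))e^{-y}$, and the Wronskian forces $B=0$. A universality argument identifies the limit up to translation (Sections 5 and 6). The condition $B=0$ fixes the translation, hence $A$, hence $\mathcal H_\alpha$.

Several ideas are borrowed. The kernel decomposition is that of exactly scale invariant cascades [BM]. The comparison with two independent copies follows Dekking and Host [DH]. The passage from a tail estimate to a randomly shifted Gumbel law follows the strategy of [LS, BDZ]. Airy corrections are known for time-inhomogeneous branching Brownian motion [MZ, NRR].

## 2. Preliminaries

### Cited results

Besides Slepian's inequality, we use the following.

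**(F1) Pickands' theorem** [P, Pi]. A centred stationary Gaussian process with covariance $(1-|t|^\alpha)_+$, $\alpha\le1$, exceeds $u$ on $[0,1]$ with probability asymptotic to $\mathcal H_\alpha(2\pi)^{-1/2}u^{2/\alpha-1}e^{-u^2/2}$ as $u\to\infty$.

**(F2) Hypercontractivity** [N]. Let $N_1,N_2$ be jointly Gaussian and equally distributed, with correlation $\varrho\ge0$. For $0\le\phi\le1$,

$$
E\phi(N_1)\phi(N_2)\le\|\phi(N_1)\|_{1+\varrho}^2\le(E\phi(N_1))^{2/(1+\varrho)}.
$$

**(F3) Poisson approximation** [AGG, Theorem 1]. Let $E_i$ be finitely many events, each independent of $(E_j)_{|j-i|>R}$, and put $p_i=P(E_i)$. Then

$$
\Big|P\Big(\bigcap_iE_i^c\Big)-e^{-\sum p_i}\Big|\le(2R+1)\sum_ip_i^2+\sum_{0<|i-j|\le R}P(E_i\cap E_j).
$$

**(F4) Parabolic cylinder functions** [DLMF, §§12.2, 12.9–12.11]. Put $n=\nu+\frac12$. Then $D_\nu''(u)=(u^2/4-n)D_\nu(u)$, and $D_\nu(u)\sim u^\nu e^{-u^2/4}$ as $u\to\infty$. As $n\to\infty$, the largest zero $u_\nu$ satisfies

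$$
u_\nu=2\sqrt n-an^{-1/6}+O(n^{-5/6}),\qquad D_\nu'(u_\nu)\sim\sqrt{2\pi}\,n^{1/12}(n/e)^{n/2}\mathrm{Ai}'(-a).
$$

With $n=1/H-1/2$ this gives

$$
x_H=\frac2H-\frac a{H^{1/3}}-\frac12+O(H^{1/3}),\qquad 
\frac{D'(x_H)}{\sqrt{2\pi}}\sim H^{2/3}(eH)^{-1/(2H)}\mathrm{Ai}'(-a).\tag{1}
$$

**(F5) Subcritical multiplicative chaos.** For $0<\beta<1$, let $\mu_\beta(dt)=e^{\beta X(t)-\beta^2EX(t)^2/2}dt$ be the chaos measure of the kernel $K_0(t)=2\log_+(1/|t|)$. For kernels that are sums of continuous, nonnegative, positive definite kernels, the law of the chaos depends only on the kernel and on $\beta$ [K]. Remy and Zhu [RZ, Theorem 1.1] proved that for $b\ge0$ and $p<1$,

$$
\begin{aligned}
&E\Big(\Gamma(1-\beta^2)\int_0^1(1-t)^b\mu_\beta(dt)\Big)^p\\
&\quad=\frac{(2\pi)^p\,\Gamma_\beta(\frac1\beta-p\beta)\,\Gamma_\beta(\frac1\beta+(1-p)\beta)\,\Gamma_\beta(\frac{b+1}\beta+(1-p)\beta)\,\Gamma_\beta(\frac{b+2}\beta+(2-p)\beta)}{\beta^{p\beta^2}\,\Gamma_\beta(\frac1\beta)\,\Gamma_\beta(\frac1\beta+\beta)\,\Gamma_\beta(\frac{b+1}\beta+\beta)\,\Gamma_\beta(\frac{b+2}\beta+(2-2p)\beta)} .
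\end{aligned}
$$

The double gamma function $\Gamma_\beta(x)$ is continuous in $\beta,x>0$, and $\Gamma_1(x)=(2\pi)^{(x-1)/2}/G(x)$. So as $\beta\uparrow1$ the right side converges, locally uniformly in $b$, to

$$
\mathfrak M_b(p)=\frac{G(2+b)\,G(4+b-2p)}{G(1-p)\,G(2-p)\,G(2+b-p)\,G(4+b-p)}.\tag{2}
$$

Recall that $G$ is entire with zeros only at $0,-1,-2,\dots$. It satisfies $G(z+1)=\Gamma(z)G(z)$, $G(1)=1$ and $G'(1)=(\log2\pi-1)/2$.

### Kernels

Let $\Delta(t)=(1-|t|)_+$. For $0\le H\le1/2$ and $0<T<1$, define the positive definite kernels

$$
K_H^\circ(t)=2(1-2H)\int_0^1\Delta(t/r)r^{2H-1}dr,\qquad 
K_{H,T}(t)=2\Delta(t)+2(1-2H)\int_T^1\Delta(t/r)r^{2H-1}dr .
$$

Integration gives $K_H=K_H^\circ+2\Delta$. Hence, for $|t|\le1$,

$$
\begin{aligned}
K_H(Tt)&=T^{2H}K_H(t)+K_H(T),\\
K_H(t)&=K_{H,T}(t)+T^{2H}K_H^\circ(t/T),\\
K_H^\circ(Tt)+2T\Delta(t)&=T^{2H}K_H(t)+K_H^\circ(T).
\end{aligned}\tag{3}
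$$

Let $S$, $W_{H,T}$ and (for $H>0$) $X_H^\circ$ be continuous centred stationary Gaussian processes with covariances $\Delta$, $K_{H,T}$ and $K_H^\circ$. On intervals of length at most $T$, the process $W_{H,T}$ has Brownian increments with variance $4T^{2H-1}\le4/T$ per unit time. Also $\operatorname{Var}W_{0,T}(t)=2+2\log(1/T)$.

We write $N(s)$ for an independent centred normal variable of variance $s$. Constants $C$ may change from line to line, but never depend on $H$.

## 3. An equation for the law of the maximum

Put $U_T(x)=P(\max_{[0,T]}X_H>x)$ and $U=U_1$.

On $[0,1]$ we have $2\Delta(t-s)=1+(1-2|t-s|)$, and the second summand is the covariance of $2B_{1/2}(t)-B_{1/2}(1)$. So $M_H$ has the law of a standard normal variable plus an independent variable. In particular $0<U<1$, and $U$ is smooth with bounded derivatives. Define $\varepsilon(x)$ by

$$
U''+HxU'+U=\varepsilon U.\tag{4}
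$$

**Lemma 4.** *For all $x$ and every integer $k\ge2$,*

$$
0\le\varepsilon\le\frac{1+U}2,\qquad \varepsilon\le\frac1k+k^4\,U^{k^{-2H}/3}.\tag{5}
$$

*Proof.* By stationarity,

$$
U_{T+h}-U_T=P\Big(\max_{[-T,0]}X_H\le x,\ \max_{[0,h]}X_H>x\Big).
$$

This is nonnegative and nonincreasing in $T$. So $T\mapsto U_T(x)$ is nondecreasing and concave.

By (3), $U_T(x)=EU\big(T^{-H}(x-N(K_H(T)))\big)$ for $T<1$. Since $K_H(T)\sim2(1-T)$ as $T\uparrow1$, Taylor's formula shows that the left derivative of $U_T$ at $T=1$ is

$$
-U''-HxU'=(1-\varepsilon)U .
$$

By concavity this derivative is at most $U_1-U_0\le U$, and at least $(U_3-U_1)/2$. The process is independent on $[0,1]$ and $[2,3]$, so $U_3\ge2U-U^2$. This proves the first claim.

Now put $g=1/k$. Let $J$ be the probability that $X_H$ exceeds $x$ on both $[0,1-g]$ and $[1,2]$. Concavity gives

$$
(1-\varepsilon)U\ge U_2-U_1\ge U_{1-g}-J\ge(1-g)U-J .
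$$

Hence $\varepsilon U\le gU+J$.

Divide each of the two intervals into at most $k^2$ cells of length $g^2$, and take one cell from each. By (3), the process on either cell is, after rescaling time, a copy of $g^{2H}X_H+N(K_H(g^2))$. Covariances between the two cells are at most $K_H(g)$. By Slepian's inequality, raising them all to $K_H(g)$ increases the probability that both maxima are at most $x$. The marginals are unchanged, so it also increases the probability that both exceed $x$.

After this change, the two copies of $X_H$ can be taken independent, with the two added normal variables having correlation

$$
\varrho=\frac{K_H(g)}{K_H(g^2)}=\frac1{1+g^{2H}} .
$$

Apply (F2) to $\phi(z)=P(g^{2H}M_H+z>x)$, whose mean is $U_{g^2}\le U$. Since $2/(1+\varrho)\ge1+g^{2H}/3$, summing over pairs of cells gives $J\le k^4U^{1+g^{2H}/3}$. ∎

## 4. From the far tail to the bulk

From now on $H$ is small enough that $H\le1/20$ and $1\le Hx_H\le2$. Put

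$$
v_H(y)=U(x_H+y)\,e^{Hx_Hy/2+Hy^2/4},\qquad d_H(y)=\frac{D(x_H+y)}{D'(x_H)},\qquad \varepsilon_H(y)=\varepsilon(x_H+y).
$$

With $q_H(y)=H^2(x_H+y)^2/4+H/2-1$, equation (4) and (F4) become

$$
v_H''=(q_H+\varepsilon_H)v_H,\qquad d_H''=q_Hd_H,\qquad d_H(0)=0,\quad d_H'(0)=1.\tag{6}
$$

By (F1) and (F4), the ratio $r=v_H/d_H$ tends, as $y\to\infty$, to

$$
A_H:=\mathcal H_{2H}\,(2\pi)^{-1/2}D'(x_H)\,e^{-Hx_H^2/4}.\tag{7}
$$

Theorem 1 will follow from $A_H\to A_*$.

**Lemma 5.** *For $y\ge0$,*

$$
v_H(y)\le C(1+y),\qquad P(|M_H-x_H|>y)\le Ce^{-y/20}.\tag{8}
$$

*For $y\ge1$,*

$$
0\le(v_Hd_H'-v_H'd_H)(y)\le\frac Cy,\qquad 0\le\log\frac{v_H(y)}{A_Hd_H(y)}\le\frac C{y^2}.\tag{9}
$$

*Proof.* **Step 1: the Wronskian.** Let $x^*=(2/H)\sqrt{1-H/2}$, the positive zero of $H^2x^2/4+H/2-1$. On $[x^*,\infty)$ the function $D^2$ is convex and tends to $0$, so $D$ is positive and decreasing there. On $[x_H,x^*]$ the function $D$ is concave. Hence $d_H(y)/y$ is nonincreasing on $(0,\infty)$, and at most $1$.

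By (6), $(d_H^2r')'=\varepsilon_Hv_Hd_H\ge0$ on $(0,\infty)$. So $d_H^2r'$ has a limit at infinity. This limit is $0$, because $d_H\to0$ and $r$ converges. Therefore

$$
(v_Hd_H'-v_H'd_H)(y)=\int_y^\infty\varepsilon_Hv_Hd_H,\qquad y\ge0.\tag{10}
$$

In particular $r$ is nonincreasing, so $v_H(y)\le y\,v_H(1)$ for $y\ge1$. On $[0,1]$ we have $v_H\le Cv_H(0)$, because $U$ decreases. Thus

$$
v_H(y)\le C(1+y)\,v_H(0)\le C(1+y),\qquad y\ge0.\tag{11}
$$

Let $m$ be the median of $M_H$. Then (11) gives $m\le x_H+C$.

**Step 2: tails around the median.** The function $\lambda=-U'/U\ge0$ satisfies

$$
\lambda'=\lambda^2-Hx\lambda+1-\varepsilon .
$$

For $m\le x\le x^*$, (5) gives $\lambda'\ge\frac14-2\lambda$. For $x\ge x^*$, the function $v_H=rd_H$ is nonincreasing at $x-x_H$, which means $\lambda\ge Hx/2\ge\frac12$. Hence $\lambda\ge1/10$ on $[m+1,\infty)$.

Similarly, by (4) and (5), the function $\lambda_-=-U'/(1-U)\ge0$ satisfies

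$$
\lambda_-'\ge\tfrac14-3\lambda_--\lambda_-^2\quad\text{on }(-\infty,m].
$$

Here we used $Hm\le3$, which holds for small $H$. If $\lambda_-<1/20$ at some point of this half-line, then $\lambda_-'>0.09$ everywhere to its left, and $\lambda_-$ takes negative values. So $\lambda_-\ge1/20$ there. We conclude that

$$
U(m+y)\le e^{-y/10},\qquad 1-U(m-y)\le e^{-y/20},\qquad y\ge0.\tag{12}
$$

When $\ell=\log(1/U)\ge2$, take $k=\lceil\ell^4\rceil\le\ell^5$ in (5). Then $k^{-2H}\ge\ell^{-1/2}$, so $\varepsilon\le\ell^{-4}+\ell^{20}e^{-\sqrt\ell/3}\le C\ell^{-4}$. With (12) and $\varepsilon\le1$ this gives

$$
\varepsilon(m+y)\le C(1+y)^{-4},\qquad y\ge0.\tag{13}
$$

**Step 3: the location of the median.** Suppose $m\le x_H$. Take $y=0$ in (10), and use (11), (13) and $d_H(s)\le s$:

$$
v_H(0)\le Cv_H(0)\int_0^\infty\frac{(1+s)^2\,ds}{(1+x_H-m+s)^4}\le\frac{Cv_H(0)}{1+x_H-m}.
$$

So in all cases $|m-x_H|\le C$. Now (8) follows from (11) and (12), and $\varepsilon_H(y)\le C(1+y)^{-4}$ for $y\ge0$.

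Inserting this bound in (10) gives the first part of (9). Since $r$ and $d_H(y)/y$ are nonincreasing, (10) also gives

$$
0\le-r'(y)=\frac1{d_H(y)^2}\int_y^\infty\varepsilon_H\,r\,d_H^2\le\frac{r(y)}{y^2}\int_y^\infty s^2\varepsilon_H(s)\,ds\le\frac{Cr(y)}{y^3}.
$$

Integrating $-r'/r$ from $y$ to $\infty$ proves the second part of (9). ∎

The second part of (9) is Theorem 2(ii).

**Lemma 6.** *Every sequence $H\to0$ has a subsequence along which $A_H\to A\in(0,\infty)$ and $P(M_H-x_H>y)\to w(y)$ for all $y$. Here $w$ is the continuous tail function of a real random variable, and*

$$
w(y)=Aye^{-y}+O(e^{-(1+\delta)y})\qquad(y\to\infty)\tag{14}
$$

*with $\delta=1/20$.*

It is essential that (14) contains no term $Be^{-y}$.

*Proof.* By (1), $Hx_H\to2$ and $q_H\to0$ locally uniformly. So $d_H(y)\to y$ locally in $C^1$. The functions $v_H$ and $v_H''$ are locally bounded, uniformly in $H$. Hence $v_H\to v$ locally in $C^1$ along a subsequence, with $v'$ locally Lipschitz. Put $w(y)=e^{-y}v(y)$. By (8), $w$ is the tail function of a real variable, and $v(y)\le C(1+y)$ for $y\ge0$.

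Passing to the limit in (5) and (6), we get, almost everywhere and for all $k\ge2$,

$$
0\le v''\le(k^{-1}+k^4w^{1/3})\,v .
$$

The choice $k=\lceil e^{y/15}\rceil+1$ gives $v''(y)=O(e^{-y/20})$. So there are constants $A\ge0$ and $B$ with

$$
v'(y)=A+O(e^{-y/20}),\qquad v(y)=Ay+B+O(e^{-y/20}).
$$

The first part of (9) gives $0\le v-yv'\le C/y$. Hence $B=0$.

If $A=0$, the nonnegative convex function $v$ tends to $0$ at both ends of the line, since $v\le e^y$. It then vanishes identically, which is impossible. So $A>0$.

Finally, by (9), all limit points of $A_H$ lie between $e^{-C/y^2}v(y)/y$ and $v(y)/y$. Letting $y\to\infty$ gives $A_H\to A$. ∎

## 5. Universality

Let $H_n\ge0$ with $H_n\to0$. Let $\Xi_n$ and $\Xi_n^\circ$ be stationary random upper semicontinuous functions $\mathbb R\to[-\infty,\infty)$. Call this sequence **admissible with constant $A>0$** if the following three conditions hold.

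* The restrictions of $\Xi_n^\circ$ to two sets at distance greater than $1$ are independent.
* For all $y$, $P(\sup_{[0,1]}\Xi_n>y)\to w(y)$, where $w$ is the continuous tail function of a real variable and satisfies (14) for some $\delta\in(0,\frac12]$.
* For each $T\in(0,1)$ there are constants $\kappa_n\to2\log(1/T)$ such that the following identities hold in law on $t\in[0,1]$, with $H=H_n$ and independent summands:

$$
\Xi_n(Tt)=T^H\Xi_n(t)-\kappa_n+N(K_H(T)),\tag{S1}
$$

$$
\Xi_n(t)=W_{H,T}(t)+T^H\Xi_n^\circ(t/T)-\kappa_n,\tag{S2}
$$

$$
\Xi_n^\circ(Tt)+\sqrt{2T}\,S(t)=T^H\Xi_n(t)-\kappa_n+N(K_H^\circ(T)).\tag{S3}
$$

By (3), the pair $X_H-x_H$, $X_H^\circ-x_H$ is admissible along any subsequence from Lemma 6, with $\kappa_n=(1-T^H)x_H$.

We now define variables that do not depend on the admissible sequence. For a large integer $k$, put

$$
\tau=\log k,\qquad L=\lceil\tau^2\rceil,\qquad t_i=\frac i{kL},\qquad z_i=2\tau-W_{0,1/k}(t_i)\qquad(0\le i<kL).
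$$

For $f\in C[0,1]$, put

$$
Z_k(f)=\frac1{eL}\sum_{i:\,z_i>\tau^{1/5}}e^{f(t_i)}z_ie^{-z_i}.
$$

**Proposition 7.** *For every admissible sequence with constant $A$, every $f\in C[0,1]$ and every $y$, both limits below exist, and*

$$
\lim_{n\to\infty}P\Big(\sup_{[0,1]}(\Xi_n+f)\le y\Big)=\lim_{k\to\infty}E\exp\big(-Ae^{-y}Z_k(f)\big).
$$

*Proof.* Constants may depend on $w$, $f$ and $y$, but not on $k$. Let $v(z)=e^zw(z)$. By (14), and since $0\le v(z)\le e^z$, we have for all real $z$

$$
|v(z)-Az|\le Ce^{-\delta z},\qquad\int_{-\infty}^zv\le C(1+z^2).\tag{15}
$$

Put $\sigma=\log L$. A Gaussian change of measure gives, for $s\ge0$,

$$
Ew\big(z+2\sigma-N(2s)\big)=e^{-z-2\sigma+s}\,Ev\big(z+2\sigma-2s-N(2s)\big).\tag{16}
$$

Fix $\eta\in(0,1)$. Write $\omega$ for any error bounded by $Ce^{-\eta^2L/C}$. Since $L\ge\log^2k$, we have $kL^2\omega\to0$ as $k\to\infty$.

Pass to any subsequence along which $P(\sup(\Xi_n+f)\le y)$ converges, say to $P_\infty$. It suffices to show that the expectation in the statement tends to $P_\infty$.

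**Step 1: one cell.** Fix $k$. Apply (S3) with $T=1/L$, and (16) with $s=\sigma-1+1/L$. They show that the tail function of $\sup_{t\in[0,1]}\big(\Xi_n^\circ(t/L)+\sqrt{2/L}\,S(t)\big)$ converges to

$$
h(z)=L^{-1}e^{-z-1+1/L}\,Ev\big(z+2-2/L-N(2s)\big).
$$

We have $Ee^{\delta N(2s)}\le L$. So (15) gives

$$
h(z)=\frac ALe^{-z-1+1/L}\Big(z+2-\frac2L\Big)+O(e^{-(1+\delta)z}),\qquad 
\int_{-\infty}^ze^uh(u)\,du\le\frac{C(z^2+\log L)}L.\tag{17}
$$

In particular the variables $\sup_{[i/L,(i+1)/L]}\Xi_n^\circ$, for $0\le i<kL$, are tight in $n$. Along a further subsequence they converge jointly in law to a stationary vector $(\xi_i)$, which we take independent of $(z_i)$. Each $\xi_i$ is independent of $(\xi_j)_{|j-i|>L+1}$. Since $P(\sqrt{2/L}\max_{[0,1]}|S|>\eta)\le\omega$,

$$
h(z+\eta)-\omega\le P(\xi_i>z)\le h(z-\eta)+\omega.\tag{18}
$$

**Step 2: two cells.** Divide $[0,1]$ into $2L$ equal cells, and let $\mathcal N$ count those on which $\Xi_n$ exceeds $z$. Use (S1), (15), and (16) with both $s$ and $\sigma$ replaced by $\log2L$. This gives

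$$
\lim_nE\mathcal N=Aze^{-z}+O(Le^{-(1+\delta)z}).
$$

Also $P(\mathcal N\ge1)\to w(z)$, and $P(\mathcal N\ge2)\le E\mathcal N-P(\mathcal N\ge1)$. Therefore

$$
\limsup_nP(\mathcal N\ge2)\le CLe^{-(1+\delta)z}.
$$

Now use (S2) with $T=1/2$. The event $\min_{[0,1]}W_{H_n,1/2}\ge-C$ is independent of $\Xi_n^\circ$ and has probability at least $1/2$. On this event, for large $n$, an exceedance of $z$ by $\Xi_n^\circ(2t)$ forces an exceedance of $z-C'$ by $\Xi_n(t)$. By stationarity,

$$
P(\xi_i>z,\ \xi_j>z)\le CLe^{-(1+\delta)z},\qquad0<|i-j|\le L+1.\tag{19}
$$

**Step 3: discretisation.** Use (S2) with $T=1/k$. With probability at least $1-kL\omega$, the oscillation of $W_{H_n,1/k}$ is at most $\eta$ on every cell $[t_i,t_{i+1}]$. For large $k$ the same bound holds for $f$. Put

$$
V_k=\max_i\big(\xi_i-z_i+f(t_i)\big).
$$

This variable has no atoms. Letting $n\to\infty$ therefore gives

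$$
P(V_k\le y-2\eta)-kL\omega\le P_\infty\le P(V_k\le y+2\eta)+kL\omega.\tag{20}
$$

The event $\{V_k>y\}$ is the union of the events $E_i=\{\xi_i>y+z_i-f(t_i)\}$.

**Step 4: indices with $z_i\le\tau^{1/5}$ are negligible.** Each $z_i$ is normal with mean $2\tau$ and variance $2\tau+2$. Since

$$
\frac{(2\tau-z)^2}{4(\tau+1)}\ge(2\tau-z)-(\tau+1),
$$

its density is at most $C\tau^{-1/2}e^{z}/k$. By (17) and (18),

$$
\begin{aligned}
\sum_iP(E_i,\ z_i\le\tau^{1/5})&\le kL\omega+\frac{CL}{\sqrt\tau}\int_{-\infty}^{\tau^{1/5}}e^zh(z-C)\,dz\\
&\le kL\omega+\frac{C(\tau^{2/5}+\log L)}{\sqrt\tau}\longrightarrow0 .
\end{aligned}
$$

**Step 5: Poisson approximation.** Condition on $(z_i)$. Let $I=\{i:z_i>\tau^{1/5}\}$, and let $p_i$ be the conditional probability of $E_i$. By (17)–(19), the error in (F3) for the events $E_i$, $i\in I$, is at most

$$
CL^2\sum_{i\in I}e^{-(1+\delta)z_i}+CkL^2\omega .
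$$

Since $E\sum_ie^{-z_i}=eL$, its expectation is at most $CL^3e^{-\delta\tau^{1/5}}+CkL^2\omega$, which tends to $0$.

Moreover, $Le^{-\delta\tau^{1/5}}\to0$. So (17) and (18) give, for large $k$,

$$
e^{-2\eta}Ae^{-y}Z_k(f)-kL\omega\le\sum_{i\in I}p_i\le e^{2\eta}Ae^{-y}Z_k(f)+kL\omega .
$$

The function $F_k(y)=E\exp(-Ae^{-y}Z_k(f))$ is $1$-Lipschitz, and $\eta$ is arbitrary. Hence Steps 4 and 5 show that $P(V_k\le y)-F_k(y)\to0$. These two steps apply at every level, in particular at $y\pm2\eta$. So (20) gives $\limsup_k|F_k(y)-P_\infty|\le2\eta$. Let $\eta\to0$. ∎

## 6. Identification of the limit

We construct a second admissible sequence, whose limit can be computed.

Fix $\beta\in(0,1)$. Given a locally finite, possibly random measure $\nu$ on $\mathbb R$, take a Poisson process of points $(t,x)$ with conditional intensity $\nu(dt)\,\beta e^{-\beta x}dx$. Let $\Xi[\nu](t)$ be the largest $x$ such that $(t,x)$ is a point, or $-\infty$ if there is none. For continuous $f$, the function $\Xi[\nu]+f$ has the law of $\Xi[e^{\beta f}\nu]$. Also, with $\mathcal G$ an independent standard Gumbel variable,

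$$
\sup_{[0,1]}(\Xi[\nu]+f)\overset d=\frac1\beta\Big(\log\int_0^1e^{\beta f}d\nu+\mathcal G\Big).\tag{21}
$$

Formula (21) holds as well for $f_b(t)=b\log(1-t)$, $b\ge0$, where $f_0=0$.

Let $\mu_\beta^\circ$ be the chaos measure of $K_0^\circ$. Take $\beta=\beta_n\uparrow1$ and $H_n=0$, and put

$$
\Xi_n=\Xi\big[A_*\Gamma(1-\beta^2)\,\mu_\beta\big],\qquad 
\Xi_n^\circ=\Xi\big[A_*\Gamma(1-\beta^2)\,e^{-\beta^2}\mu_\beta^\circ\big].
$$

**Lemma 8.** *This sequence is admissible with constant $A_*$. Moreover $\sup_{[0,1]}(\Xi_n+f_b)$ converges in law to a variable $Y_b$ with*

$$
Ee^{pY_b}=A_*^p\,\Gamma(1-p)\,\mathfrak M_b(p),\qquad p<1.\tag{22}
$$

*Proof.* The convergence follows from (21), (2) and $Ee^{p\mathcal G}=\Gamma(1-p)$, by convergence of moment generating functions. The independence condition holds because $K_0^\circ$ is supported in $[-1,1]$.

Put $\kappa=(\beta+1/\beta)\log(1/T)$. By (3) and the uniqueness statement in (F5), we have the following identities in law on $[0,1]$:

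$$
\begin{aligned}
\mu_\beta(T\,dt)&=e^{\beta(N(K_0(T))-\kappa)}\mu_\beta(dt),\\
\mu_\beta(dt)&=e^{\beta(W_{0,T}(t)-\kappa)}\,e^{-\beta^2}\mu_\beta^\circ(dt/T),\\
e^{\beta\sqrt{2T}S(t)}\,e^{-\beta^2}\mu_\beta^\circ(T\,dt)&=e^{\beta(N(K_0^\circ(T))-\kappa)}\mu_\beta(dt).
\end{aligned}
$$

They give (S1)–(S3).

It remains to prove (14) for $w_*(y)=P(Y_0>y)$. For $0<\operatorname{Re}p<1$,

$$
\int_{\mathbb R}e^{py}w_*(y)\,dy=\Phi(p):=\frac{A_*^p\,\Gamma(1-p)\,\mathfrak M_0(p)}p .
$$

By (F5), $\mathfrak M_0$ is the moment function of a positive random variable. So it is bounded on $|\operatorname{Re}p|\le\frac12$. Furthermore,

$$
\frac{\mathfrak M_0(p)}{\mathfrak M_0(p-1)}=\frac{\Gamma(1-p)\Gamma(2-p)^2\Gamma(4-p)}{\Gamma(4-2p)\Gamma(5-2p)},
$$

and by Stirling's formula this ratio grows at most polynomially in $|\operatorname{Im}p|$. Because of its factor $\Gamma(1-p)$, the function $\Phi$ therefore decays exponentially in the strip $\frac12\le\operatorname{Re}p\le\frac32$. Its only pole there is $p=1$.

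The functional equation of $G$ gives

$$
\Phi(1-z)=\frac{A_*}{z^2}\cdot\frac{A_*^{-z}\,\Gamma(1+2z)\,G(1+2z)}{(1-z^2)\,G(1+z)^4}.
$$

The second factor equals $1$ at $z=0$. Its derivative there is

$$
-\log A_*-2\gamma-(\log2\pi-1)=0,
$$

by the definition of $A_*$. So $\Phi(p)=A_*(p-1)^{-2}+O(1)$ near $p=1$. Moving the contour of Laplace inversion from $\operatorname{Re}p=\frac12$ to $\operatorname{Re}p=\frac32$ yields

$$
w_*(y)=A_*ye^{-y}+O(e^{-3y/2}).\qquad∎
$$

**Proof of Theorems 1 and 2.** Take a subsequence as in Lemma 6, with limits $A$ and $w$. Put $s=\log(A/A_*)$. Apply Proposition 7 with $f=0$ to this subsequence and to the sequence of Lemma 8. We obtain

$$
w(y)=w_*(y-s)=A(y-s)e^{-y}+O(e^{-3y/2}).
$$

Comparison with (14) forces $s=0$. Thus every subsequential limit is the same, and

$$
A_H\to A_*,\qquad M_H-x_H\Rightarrow Y_0=Y .
$$

Moments converge by (8). This proves Theorem 2(i), and part (ii) was proved in Lemma 5.

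By (1), $Hx_H^2/4=1/H-aH^{-1/3}-\frac12+o(1)$. Solving (7) for $\mathcal H_{2H}$ and using (1) again,

$$
\mathcal H_{2H}\sim A_*\,\frac{\exp\big(1/H-aH^{-1/3}-\frac12\big)}{H^{2/3}(eH)^{-1/(2H)}\,\mathrm{Ai}'(-a)} .
$$

This is Theorem 1. ∎

**Proof of the Corollary.** If $r_j$ has a pole at $0$, expand $\log\Gamma(r_j)$ by Stirling's series to sufficiently high order. Otherwise use $\Gamma(r_j)=\Gamma(1+r_j)/r_j$ and Taylor's formula. It follows that the logarithm of the product equals

$$
P_1(1/\alpha)+P_2(1/\alpha)\log\alpha+o(1)
$$

for some polynomials $P_1,P_2$. By Theorem 1, $\log\mathcal H_\alpha+a(2/\alpha)^{1/3}$ has this form too. But $\alpha^{-1/3}$ does not. ∎

## 7. Proof of Theorem 3

We first show that, for every $b\ge0$,

$$
E\sup_{[0,1]}(X_H+f_b)-x_H\longrightarrow EY_b=-2\gamma-\psi(2+b)-\psi(3+b),\qquad\psi=\Gamma'/\Gamma.\tag{23}
$$

Both admissible sequences have constant $A_*$. So Proposition 7 gives them the same limit for the continuous function $\max(f_b,-R)$. This truncation changes $P(\sup(\Xi_n+f_b)\le y)$ by at most $P(\sup\Xi_n>y+R)$. Letting $R\to\infty$ shows that $\sup(X_H+f_b)-x_H\Rightarrow Y_b$.

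The supremum lies between $\max_{[0,1/2]}X_H-b\log2$ and $M_H$. After subtracting $x_H$, both are bounded in $L^2$, by (8) and (S1). So the means converge. The value of $EY_b$ follows by differentiating (22) at $p=0$ and using $(G'/G)(z+1)=(G'/G)(z)+\psi(z)$. This proves (23).

**The expected maximum.** We have $E\max_{[0,1]}B_H=\sqrt{H/2}\,EM_H$ and $EY_0=-5/2$. The first formula now follows from (1).

**The storage process.** Put $\tilde B=\sqrt{2/H}\,B_H$, and

$$
e_H=E\sup_{t\ge0}\big(\tilde B(t)-t\big),\qquad e_H(b)=E\sup_{0\le t<b}\big(\tilde B(t)+b\log(1-t/b)\big).
$$

Let $R_j=\max_{[0,2^j]}\tilde B$. The difference $R_j-R_{j-1}$ has the law of $2^{jH}(M_H-\max_{[0,1/2]}X_H)$. Hence $\|R_j-R_0\|_2\le Cj2^{jH}$. For $J\ge1$, restricting the supremum in $e_H$ to $[0,2^J]$ therefore changes $e_H$ by at most

$$
\sum_{j>J}E\big(R_j-R_0+1-2^{j-1}\big)_+\le C\sum_{j>J}j^22^{-j/2}.
$$

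Also $b\log(1-t/b)\le-t$, and the two sides agree in the limit $b\to\infty$, locally uniformly in $t$. It follows that $e_H(b)\to e_H$ as $b\to\infty$, uniformly for small $H$.

For fixed $b$, self-similarity gives

$$
e_H(b)=b^H\,E\sup_{[0,1]}\big(X_H+f_{b^{1-H}}\big)=x_H+2\log b+EY_b+o(1).
$$

Here we used (23), monotonicity of the supremum in $b$, continuity of $b\mapsto EY_b$, and $Hx_H\to2$. Since $2\log b+EY_b\to-2\gamma$ as $b\to\infty$, we get $e_H=x_H-2\gamma+o(1)$.

Define $\theta$ by $\theta^{1-H}=\sqrt{H/2}/c$. Rescaling time by $\theta$ gives $EQ_H=\sqrt{H/2}\,\theta^He_H$. Since $He_H=2+O(H^{2/3})$,

$$
\theta^He_H=e_H+2\log\theta+o(1)=x_H-2\gamma+\log\frac H{2c^2}+o(1).
$$

With (1), this is the second formula.

**The constant on a finite interval.** Put $p=\sqrt H\rho^H$. Under the probability density $e^{pX_H(0)-p^2/(2H)}$, the process $p(X_H(t)-X_H(0))$, $t\in[0,1]$, has the law of $\sqrt2B_H(\rho t)-(\rho t)^{2H}$. Therefore

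$$
\mathcal H_{2H}[0,\rho]=e^{px_H-p^2/(2H)}\,Ee^{p(M_H-x_H)} .
$$

The last expectation tends to $1$ by (8). The exponent equals $2H^{-1/2}-\frac12+o(1)$ by (1). ∎
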